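\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\bS{\mathbb{S}}
\def\mM{\mathfrak{M}}
\def\bm{\mathbf{m}}
\def\ri{\mathrm{i}}
\def\1{\mathbf{1}}
\def\qed{\hfill$\Box$}

\begin{document}

\title{\bf Particle--Hole Representation\\ of the Dyson Model for All $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At $\beta=2$ the Dyson model with infinitely many particles is determinantal, and in equilibrium it is a gas of free fermions. We diagonalize the equilibrium model for every $\beta>0$. We construct a unitary map from the $L^2$ space of the $\mathrm{Sine}_\beta$ process onto an $L^2$ space of particle--hole configurations in momentum space, which turns the transition semigroup and the translations into multiplication operators. This is the spectral resolution of the Calogero--Sutherland gas in infinite volume at positive density. If $\beta/2=p/q$ in lowest terms, the states consist of $qr$ particles to the right of the Fermi sea, $ql$ particles to its left and $p(r+l)$ holes. Each such state occurs exactly once, and there are no others. If $\beta$ is irrational, almost every excited state has infinitely many particles. For all $\beta$ the generator has purely absolutely continuous spectrum $[0,\infty)$ on the complement of the constants. The proof rests on an identity by which the Jack transform intertwines the Dixon--Anderson kernel with the branching kernel of signatures.

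\vskip 0.3cm
\noindent{\bf AMS 2020 Subject classifications:} 60B20, 60K35, 82C22, 82B23, 33C52

\vskip 0.3cm
\noindent{\bf Keywords:} the Dyson model, $\mathrm{Sine}_\beta$ process, Calogero--Sutherland model, Jack polynomials, Plancherel theorem, fractional statistics
\end{abstract}

\section{Introduction and Results}

The Dyson model with parameter $\beta>0$ is the system of repelling Brownian particles
\begin{equation}
dX_i(t)=dB_i(t)+\theta\sum_{j\ne i}\frac{dt}{X_i(t)-X_j(t)},\qquad \theta=\frac{\beta}{2},
\label{eq:Dyson}
\end{equation}
introduced in \cite{Dys62}. At $\beta=2$ it can be solved. Katori and Tanemura \cite{KT13} represented it by independent complex Brownian motions weighted by a determinant of entire functions. Their representation, unlike the $h$-transform, remains meaningful for infinitely many particles, and it yields the determinantal correlations of \cite{KT10}. In equilibrium the infinite system is a gas of free fermions \cite{Spo87}: its $L^2$ space is spanned by particle--hole excitations of a Fermi sea, on which the semigroup is diagonal.

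For other values of $\beta$ infinite dynamics have been constructed \cite{Osa12,Tsa16,AL26}, and there are formulas for the static correlations \cite{Oko97,QV25,AN26}. What is expected of the dynamics comes from the Calogero--Sutherland gas \cite{Sut72}, whose Hamiltonian is conjugate to the generator. It should be an ideal gas of particles and holes with the fractional statistics of Haldane \cite{Hal91}. Ha \cite{Ha94} computed the two-time density correlation for $\theta=p/q$ and found that only states with $q$ particles and $p$ holes contribute to it; see also \cite{LPS95}. Such computations concern particular observables. To our knowledge the whole Hilbert space of the infinite system, and the spectral type of its generator, have not been determined for any $\beta\ne2$. In the present paper we determine them for every $\beta>0$.

Let $\mM$ be the space of locally finite configurations on $\R$ with the vague topology, and let $\tau_s$ be the shift by $s$. We approach (\ref{eq:Dyson}) through $N$ particles on the circle $\R/N\Z$,
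\begin{equation}
dX_i=dB_i+\frac{\theta\pi}{N}\sum_{j\ne i}\cot\frac{\pi(X_i-X_j)}{N}\,dt ,
\label{eq:ring}
\end{equation}
which is well posed for all $\beta>0$ \cite{CL01}. A configuration on the circle is identified with its periodic lift in $\mM$. In the variables $u_i=e^{2\pi\ri X_i/N}$ the reversible measure is the circular ensemble $\sigma_N\propto\prod_{i<j}|u_i-u_j|^\beta$. It converges to the law $\sigma$ of the $\mathrm{Sine}_\beta$ process of unit intensity \cite{KS09,VV09,Nak14}.

A {\it signature} is a vector $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\Z^N$. We write $\bS_N$ for the set of these, and put
\[
|\lambda|=\sum_i\lambda_i,\qquad \ell_i=\lambda_i-\theta(i-1).
\]
The monic Jack polynomials $P_\lambda(u)$, $\lambda\in\bS_N$, with parameter $\alpha=1/\theta$ in the notation of \cite{Mac95}, form an orthogonal basis of the space $L^2(\sigma_N)$ of symmetric functions. The semigroup of (\ref{eq:ring}) multiplies $P_\lambda$ by $e^{-tE_N(\lambda)}$, where
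\[
E_N(\lambda)=\frac{2\pi^2}{N^2}\sum_{i=1}^N\Big(\lambda_i^2+\theta(N+1-2i)\lambda_i\Big).
\]
The problem is to find out which states survive as $N\to\infty$, and with what multiplicity. We use two Markov kernels which lower $N$.

The first kernel acts on positions. Put $t_i=u_i/(1-u_i)$ and let $(w_1,\dots,w_N)$ have the Dirichlet distribution with parameters $(\theta,\dots,\theta)$. Let $t'_1,\dots,t'_{N-1}$ be the zeros of $s\mapsto\sum_iw_i\prod_{k\ne i}(s-t_k)$, and set
\[
v_j=\frac{t'_j}{1+t'_j},\qquad \Lambda F(u)=\E\,F(v).
\]
This is the Dixon--Anderson kernel. For every $\varepsilon\ge0$ the probability measures
\begin{equation}
\mathrm{const}\cdot\prod_{i=1}^N|1-u_i|^{4\varepsilon}\,\sigma_N(du),\qquad N\ge1,
\label{eq:HP}
\end{equation}
are consistent under it \cite{Ner03,AN21}. Taking $\varepsilon=0$ we obtain a Markov chain $(u^{(N)})_{N\ge1}$ with marginals $\sigma_N$ and backward transitions $\Lambda$. The corresponding configurations $\xi_N\in\mM$ converge almost surely to a configuration $\xi$ with law $\sigma$ (Lemma \ref{lem:pos}).

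The second kernel acts on momenta. For $\lambda\in\bS_N$ and $n\le N$ define
\begin{equation}
\frac{P_\lambda(u_1,\dots,u_n,1^{N-n})}{P_\lambda(1^N)}
=\sum_{\mu\in\bS_n}L(\lambda,\mu)\frac{P_\mu(u_1,\dots,u_n)}{P_\mu(1^n)} .
\label{eq:L}
\end{equation}
The matrix $L$ is stochastic. For $n=N-1$ it vanishes unless $\lambda_i\ge\mu_i\ge\lambda_{i+1}$ for all $i$, which we write as $\mu\prec\lambda$.

Let $\lambda^+$ and $\lambda^-$ be the partitions formed by the positive parts of $\lambda$ and by the absolute values of its negative parts. A prime denotes the conjugate partition. Let $\omega_N(\lambda)$ be the point with coordinates
\[
a_i^\pm=\lambda_i^\pm/N,\qquad b_j^\pm=(\lambda^\pm)'_j/N,\qquad \delta^\pm=|\lambda^\pm|/N
\]
in the space $(\R_+^\infty\times\R_+^\infty\times\R_+)^2$, which carries the product topology. We write $\lambda(N)\to\omega$ if $\omega_N(\lambda(N))\to\omega$. The possible limits form the set $\Omega$ of points with nonincreasing sequences $a^\pm,b^\pm$ such that
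\[
\gamma^\pm\equiv\delta^\pm-\sum_i(a_i^\pm+b_i^\pm)\ge0,\qquad b_1^++b_1^-\le1 .
\]
We call the nonzero $a_i^+$ and $a_i^-$ the right and left {\it particles} of $\omega$, and the nonzero $b_j^\pm$ its {\it holes}. Okounkov and Olshanski \cite{OO98} proved that the left side of (\ref{eq:L}) along a sequence $\lambda(N)$ converges uniformly on the torus for every $n$ if and only if $\lambda(N)\to\omega$ for some $\omega\in\Omega$. The limit is then $\prod_{j\le n}\phi_\omega(u_j)$, where
\begin{equation}
\phi_\omega(u)=\prod_{\pm}e^{\gamma^\pm(u^{\pm1}-1)}
\prod_i\frac{1+b_i^\pm(u^{\pm1}-1)}{\big(1-a_i^\pm(u^{\pm1}-1)/\theta\big)^{\theta}} .
\label{eq:phi}
\end{equation}
We denote its coefficients by $L(\omega,\mu)=\lim L(\lambda(N),\mu)$. The momentum and the energy of $\omega$ are
\[
\Pi(\omega)=2\pi(\delta^+-\delta^-),\qquad
E(\omega)=2\pi^2\sum_\pm\Big(\theta\delta^\pm+\sum_i(a_i^\pm)^2-\theta\sum_j(b_j^\pm)^2\Big).
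\]

The two kernels become the same operator once the Jack polynomials are suitably normalized. Let $\Gamma_*(s)$ be $\Gamma(s)$ away from the poles, and the residue of $\Gamma$ at a pole. Put $\Psi_\lambda=\psi(\lambda)P_\lambda$, where
\begin{equation}
\psi(\lambda)=(-1)^{|\lambda|}\prod_{i<j}\frac{\Gamma(\ell_i-\ell_j+1)}{\Gamma(\ell_i-\ell_j+1-\theta)}
\prod_{i=1}^N\frac{\Gamma(1+\theta(i-1))}{\Gamma_*(1-\ell_i)\,\Gamma_*(1+\theta(N-1)+\ell_i)} .
\label{eq:psi}
\end{equation}
By the norm formula of \cite[VI.10]{Mac95}, $m(\lambda)\equiv\|\Psi_\lambda\|^2$ is given by
\begin{equation}
m(\lambda)=\frac{C_N\prod_{i<j}f_\theta(\ell_i-\ell_j)}{\prod_i\Gamma_*(1-\ell_i)^2\,\Gamma_*(1+\theta(N-1)+\ell_i)^2},
\quad f_\theta(d)=\frac{\Gamma(d+1)\Gamma(d+\theta)}{\Gamma(d)\Gamma(d+1-\theta)},
\label{eq:m}
\end{equation}
where $C_N$ is fixed by $m(0)=1$. The {\it type} $(r,l)$ of $\lambda$ counts the poles met in the two denominators:
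\[
r=\sharp\{i:\theta(i-1)\in\Z,\ \lambda_i>\theta(i-1)\},\quad
l=\sharp\{i:\theta(N-i)\in\Z,\ \lambda_i<-\theta(N-i)\}.
\]
The types that occur are all pairs of nonnegative integers if $\theta$ is rational, and the four pairs in $\{0,1\}^2$ if it is not. Neither $r$ nor $l$ can decrease on passing from $\mu$ to $\lambda\succ\mu$. Let $\bS_N^{r,l}$ be the set of signatures of type $(r,l)$. Our key identity is the following.

\begin{proposition}\label{prop:key}
For $N\ge2$ and $\mu\in\bS_{N-1}^{r,l}$,
\begin{equation}
\Lambda\Psi_\mu=\sum_{\lambda\in\bS_N^{r,l}}L(\lambda,\mu)\Psi_\lambda\quad\mbox{in }L^2(\sigma_N),
\qquad
m(\mu)=\sum_{\lambda\in\bS_N^{r,l}}L(\lambda,\mu)\,m(\lambda).
\label{eq:key}
\end{equation}
\end{proposition}

For each type put
\[
m_N^{r,l}=\sum_{\lambda\in\bS_N^{r,l}}m(\lambda)\,\delta_{\omega_N(\lambda)},\qquad
O_{r,l}=\{\omega\in\Omega:L(\omega,\mu)>0\mbox{ for some $\mu$ of type }(r,l)\}.
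\]
We say that $m_N^{r,l}$ converges {\it locally} to a measure on $O_{r,l}$ if every point of $O_{r,l}$ has a neighborhood such that the integrals of all bounded continuous functions supported in it converge. The main theorem of the paper is the following.

\begin{theorem}\label{thm:main}
Let $\beta>0$.

\noindent{\rm (i)} For each type, $m_N^{r,l}$ converges locally to a $\sigma$-finite measure $M_{r,l}$ on $O_{r,l}$.

\noindent{\rm (ii)} There is a unique unitary operator
\[
U:\ L^2(\mM,\sigma)\longrightarrow\bigoplus_{(r,l)}L^2(\Omega,M_{r,l})
\]
which, for every $n$ and $\mu\in\bS_n^{r,l}$, maps $\E[\Psi_\mu(u^{(n)})\,|\,\xi]$ to the element $L(\cdot,\mu)$ of the summand $L^2(\Omega,M_{r,l})$.

\noindent{\rm (iii)} Let $\chi_N:\bS_N\to\mathbb{C}$ be uniformly bounded, and suppose that $\chi_N(\lambda(N))\to\chi(\omega)$ whenever $\lambda(N)\to\omega$. Let $\widehat\chi_N$ be the operator $P_\lambda\mapsto\chi_N(\lambda)P_\lambda$. If $G_N(u^{(N)})\to G(\xi)$ in $L^2$, then $(\widehat\chi_NG_N)(u^{(N)})\to(U^{-1}\chi UG)(\xi)$ in $L^2$.

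\noindent{\rm (iv)} The stationary solutions of (\ref{eq:ring}) converge in finite-dimensional distributions to a Markov process on $\mM$ reversible for $\sigma$. Its semigroup $T_t$ and the shifts satisfy
\[
U(T_tF)=e^{-tE}\,UF,\qquad U(F\circ\tau_s)=e^{\ri s\Pi}\,UF,\qquad F\in L^2(\mM,\sigma).
\]
\end{theorem}

We call $U$ the {\it particle--hole representation} of the Dyson model. Its simplest case is $n=1$. Given $\xi$, we have $u^{(1)}=(Y+\ri)/(Y-\ri)$, and by \cite{AN21} and the proof of Lemma \ref{lem:pos},
\[
\E[e^{\ri sY}\,|\,\xi]=\Phi_\xi\Big(\frac{\ri s}{\pi\theta}\Big)^{-\theta},\qquad
\Phi_\xi(z)=\lim_{R\to\infty}\prod_{X\in\xi,\,|X|\le R}\Big(1-\frac zX\Big).
\]
Here $\Phi_\xi$ is the entire function on which the representation of \cite{KT13} is built. For $k\ge1$, $U$ maps $-k^{-1}\E[(u^{(1)})^k|\xi]$ to the $k$-th Fourier coefficient of $\phi_\omega$ in the summand $(1,0)$.

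The next theorem says which excitations occur. Note that $M_{0,0}$ is the unit mass at $\omega=0$ and corresponds to the constants.

\begin{theorem}\label{thm:content}
The measures $M_{r,l}$ are nonzero and mutually singular. Thus $U$ maps onto $L^2(\Omega,\sum M_{r,l})$, and the representation has multiplicity one. Moreover, the following hold.

\noindent{\rm (i)} Let $\theta=p/q$ in lowest terms. Then $M_{r,l}$-almost every $\omega$ has $\gamma^\pm=0$, exactly $qr$ right and $ql$ left particles, and exactly $p(r+l)$ holes. Place the particles at $x=\pm(1+2a_i^\pm/\theta)$ and the holes at $y=\pm(1-2b_j^\pm)\in(-1,1)$. On the set of all such configurations, $M_{r,l}$ is a positive multiple of
\begin{equation}
\frac{\prod_{i<i'}|x_i-x_{i'}|^{2\theta}\prod_{j<j'}|y_j-y_{j'}|^{2/\theta}}{\prod_{i,j}(x_i-y_j)^2}
\prod_i(x_i^2-1)^{\theta-1}dx_i\prod_j(1-y_j^2)^{1/\theta-1}dy_j ,
\label{eq:density}
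\end{equation}
and
\[
\Pi=\pi\Big(\theta\sum_ix_i-\sum_jy_j\Big),\qquad
E=\frac{\pi^2\theta}{2}\Big(\theta\sum_i(x_i^2-1)+\sum_j(1-y_j^2)\Big).
\]

\noindent{\rm (ii)} Let $\theta$ be irrational. Then $M_{r,l}$-almost every $\omega$ has infinitely many right particles if $r=1$, and $\delta^+=0$ if $r=0$. The same holds on the left with $l$ in place of $r$.
\end{theorem}

At $\beta=2$, (\ref{eq:density}) is a squared Cauchy determinant and we recover free fermions. For $(r,l)=(1,0)$ it is the weight found by Ha \cite{Ha94}, up to a factor $\Pi^2$. Part (i) proves the completeness of the fractional particle--hole states at every rational coupling, including $\beta=1$ and $\beta=4$. Part (ii) shows that no description by finitely many excitations exists at irrational coupling.

Write $T_t=e^{-t\mathsf H}$. The absence of a spectral gap at $\beta=2$ was shown in \cite{Suz25}. For all $\beta$ we obtain the spectral type.

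\begin{corollary}\label{cor:ac}
For every $\beta>0$, the restriction of $\mathsf H$ to the orthogonal complement of the constants has purely absolutely continuous spectrum, equal to $[0,\infty)$.
\end{corollary}

Finally we check that $\mathsf H$ has the Dirichlet form expected from (\ref{eq:Dyson}).

\begin{proposition}\label{prop:form}
Let $F(\xi)=G(\int\varphi_1d\xi,\dots,\int\varphi_kd\xi)$, where $\varphi_i\in C_0^\infty(\R)$ and $G$ is real, smooth and bounded with bounded derivatives. Then $F$ is in the domain of $\mathsf H$, and
$\langle F,\mathsf HF\rangle=\frac12\E\sum_{X\in\xi}(\partial F/\partial X)^2$.
\end{proposition}

At $\beta=2$ the scheme of our proof is known in representation theory. There the two chains arise from harmonic analysis on $U(\infty)$ \cite{BO01,Ols03a}. The splitting into blocks at integer parameters was found by Kerov, Olshanski and Vershik \cite{KOV04} for the infinite symmetric group, and by Osinenko \cite{Osi12} for $U(\infty)$. The weights (\ref{eq:m}) are a degeneration of Olshanski's $zw$-measures with Jack parameter \cite{Ols03b}. We borrow this scheme. For general $\beta$ there is no group, and Proposition \ref{prop:key} takes its place.

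In contrast to \cite{KT13}, our results concern the model in equilibrium, defined as the limit in Theorem \ref{thm:main} (iv). We do not prove that the functions in Proposition \ref{prop:form} form a core. For irrational $\theta$ we do not decide whether $\gamma^\pm=0$.

Sections 2 to 6 contain the proofs of the five statements above, in the order in which they were given.

\section{Proof of Proposition \ref{prop:key}}

We recall some facts from \cite[VI.10]{Mac95} and \cite{OO97}. The {\it content} of the box $(i,j)$ is $c=j-1-\theta(i-1)$. For a partition $\lambda$, let $H(\lambda)$ and $H'(\lambda)$ be the products over its boxes of $\mathrm{arm}+\theta\,\mathrm{leg}+\theta$ and of $\mathrm{arm}+\theta\,\mathrm{leg}+1$. If $\lambda$ has at most $N$ rows and $d_{ij}=\ell_i-\ell_j$, then
\begin{equation}
\begin{aligned}
H(\lambda)&=\prod_i\frac{\Gamma(\ell_i+\theta N)}{\Gamma(\theta)}\prod_{i<j}\frac{\Gamma(d_{ij})}{\Gamma(d_{ij}+\theta)},\\
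H'(\lambda)&=\prod_i\Gamma(\ell_i+\theta(N-1)+1)\prod_{i<j}\frac{\Gamma(d_{ij}+1-\theta)}{\Gamma(d_{ij}+1)}.
\end{aligned}
\label{eq:hooks}
\end{equation}
Put $Q_\lambda=(H/H')P_\lambda$ and $q_\lambda(b)=H'(\lambda)^{-1}\prod(b+c)$, the product being over the boxes. The Cauchy identity, the evaluation formula and the binomial formula are
\begin{gather}
\prod_{i,k}(1-u_is_k)^{-\theta}=\sum_\lambda P_\lambda(u)Q_\lambda(s),\qquad Q_\lambda(1^K)=q_\lambda(K\theta),
\label{eq:Cauchy}\\
\frac{P_\lambda(1+y_1,\dots,1+y_K)}{P_\lambda(1^K)}=\sum_{\kappa\subset\lambda}\binom\lambda\kappa\frac{P_\kappa(y)}{P_\kappa(1^K)} .
\label{eq:binom}
\end{gather}
The coefficients $\binom\lambda\kappa$ do not depend on $K$, and $\binom\lambda\lambda=1$. For a partition $\kappa$ with fewer than $N$ rows put $\rho_\kappa=P_\kappa(1^{N-1})/P_\kappa(1^N)$. Then
\begin{equation}
\E P_\kappa(t')=\rho_\kappa P_\kappa(t),\qquad
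\sum_{\mu\in\bS_{N-1}}L(\lambda,\mu)\binom\mu\kappa=\rho_\kappa\binom\lambda\kappa .
\label{eq:eigen}
\end{equation}
The first identity is the integral representation of \cite{OO97}. Being polynomial, it holds for complex $t$. The second follows from (\ref{eq:L}) and (\ref{eq:binom}) with $K=N$ and $y_N=0$.

Let $\psi_N(\lambda;z,z')$ be defined by (\ref{eq:psi}) with the last product replaced by
\[
\prod_{i=1}^N\frac{\Gamma(1+z+z'+\theta(i-1))}{\Gamma(1+z-\ell_i)\,\Gamma(1+z'+\theta(N-1)+\ell_i)} .
\]
For $\mu\prec\lambda$ put $R_{\lambda\mu}(z,z')=\psi_N(\lambda;z,z')/\psi_{N-1}(\mu;z,z')$. Pair $\mu_i$ with $\lambda_i$ in the denominators containing $z$, and with $\lambda_{i+1}$ in those containing $z'$. By interlacing, $R_{\lambda\mu}$ is a polynomial times
\begin{equation}
\frac{\Gamma(1+z+z'+\theta(N-1))}{\Gamma(1+z+\theta(N-1)-\lambda_N)\,\Gamma(1+z'+\theta(N-1)+\lambda_1)} .
\label{eq:R}
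\end{equation}
Evaluating the polynomial which defines $t'$ at $s=-1$ gives
\[
\zeta\equiv\frac{\prod_i(1-u_i)}{\prod_j(1-v_j)}=\sum_iw_i(1-u_i).
\]

\begin{lemma}\label{lem:zw}
For $z,z'\ge0$ and $\mu\in\bS_{N-1}$ we have, in $L^2(\sigma_N)$,
\begin{equation}
\E\big[\zeta^z\bar\zeta^{z'}P_\mu(v)\big]=\sum_{\lambda\succ\mu}L(\lambda,\mu)R_{\lambda\mu}(z,z')P_\lambda(u).
\label{eq:zw}
\end{equation}
\end{lemma}

\noindent{\it Proof.} Suppose first that $z'=0$ and that $\mu$ is a partition. For a function $g$ on partitions with at most $N$ rows define the formal power series
\[
\mathcal T_Ng=\prod_i(1-u_i)^b\sum_\lambda g(\lambda)q_\lambda(b)P_\lambda(u).
\]
Put $s_k=1+y_k$, $k\le K$, in (\ref{eq:Cauchy}) and use $1-u(1+y)=(1-u)(1-ty)$. Comparing the coefficients of $Q_\kappa(y)$ by means of (\ref{eq:binom}) gives
\[
\mathcal T_N\binom{\cdot}{\kappa}=q_\kappa(b)P_\kappa(t)
\]
for $b=K\theta$, $K\ge N$. Every Taylor coefficient is a polynomial in $b$, so this holds for all $b$. By (\ref{eq:eigen}) we get $\Lambda\mathcal T_{N-1}g=\mathcal T_NLg$ for $g=\binom{\cdot}{\kappa}$. By triangularity the indicator of $\mu$ is a series in these functions, and only finitely many terms contribute in each degree. Hence the identity holds for this indicator. With $b=-z$ it reads
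\[
\E[\zeta^zP_\mu(v)]=\sum_\lambda L(\lambda,\mu)\frac{q_\lambda(-z)}{q_\mu(-z)}P_\lambda(u)
\]
as a Taylor series at $u=0$. The ratios are polynomials in $z$, and the zeros of $q_\mu(-z)$ are covered by continuity. By (\ref{eq:hooks}), $q_\lambda(-z)=\psi_N(\lambda;z,0)$, while $R_{\lambda\mu}(z,0)=0$ if $\lambda_N<0$.

If all $|u_i|<1$, the $t_i$ lie in the half-plane $\mathrm{Re}\,t>-1/2$. So do the $t'_j$, which are in their convex hull, and hence $|v_j|<1$. The left side is therefore a bounded holomorphic function on the polydisc, continuous at the boundary points with all $u_i\ne1$. Taking radial limits proves (\ref{eq:zw}) in this case.

Next let $\mu$ be arbitrary, and let $z'=k\ge0$ be an integer with $\mu_{N-1}+k\ge0$. Write $\mu+k$ for $\mu+(k,\dots,k)$. On the torus $\bar\zeta=-\zeta\prod v_j/\prod u_i$, so that
\[
\zeta^z\bar\zeta^kP_\mu(v)=(-1)^k\Big(\prod_iu_i\Big)^{-k}\zeta^{z+k}P_{\mu+k}(v).
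\]
Moreover $L(\lambda+k,\mu+k)=L(\lambda,\mu)$ and $\psi_N(\lambda+k;z+k,0)=(-1)^{kN}\psi_N(\lambda;z,k)$. Thus (\ref{eq:zw}) holds for all large integers $z'$.

Finally, $|\zeta|\le2$ and $\mathrm{Re}\,\zeta>0$. Hence the coefficient of a given $P_\lambda$ on the left of (\ref{eq:zw}) is holomorphic in $\mathrm{Re}\,z'>0$, continuous up to the boundary, and bounded by $C2^{\mathrm{Re}\,z'}e^{\pi|\mathrm{Im}\,z'|/2}$. The coefficient on the right is holomorphic with polynomial growth, by (\ref{eq:R}). Carlson's theorem shows that the two agree. \qed

\medskip
For $\lambda$ of type $(r,l)$ we have $\psi_N(\lambda;\varepsilon,\varepsilon)=\varepsilon^{r+l}(\psi(\lambda)+o(1))$ as $\varepsilon\downarrow0$. Since types are monotone, $R_{\lambda\mu}(0,0)$ equals $\psi(\lambda)/\psi(\mu)$ if $\lambda$ and $\mu$ have the same type, and vanishes otherwise. So (\ref{eq:zw}) at $z=z'=0$ is the first identity in (\ref{eq:key}).

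For the second, put $V_N=\prod_i|1-u_i|^{2\varepsilon}$, so that $|\zeta|^{2\varepsilon}=V_N(u)/V_{N-1}(v)$. We have
\[
V_N=\sum_\lambda\psi_N(\lambda;\varepsilon,\varepsilon)P_\lambda .
\]
This is a form of Kadell's integral \cite{Kad97}. It also follows from the classical case $N=1$ by induction, using (\ref{eq:zw}) and $\sum_\mu L(\lambda,\mu)=1$. By the consistency of (\ref{eq:HP}),
\[
\frac{\big\langle\E[|\zeta|^{2\varepsilon}P_\mu(v)],V_N\big\rangle}{\|V_N\|^2}
=\frac{\int\Lambda(P_\mu/V_{N-1})\,V_N^2\,d\sigma_N}{\|V_N\|^2}
=\frac{\langle P_\mu,V_{N-1}\rangle}{\|V_{N-1}\|^2}.
\]
Parseval's identity turns this into
\begin{equation}
\sum_{\lambda\succ\mu}L(\lambda,\mu)\,\psi_N(\lambda;\varepsilon,\varepsilon)^2\|P_\lambda\|^2
=\frac{\|V_N\|^2}{\|V_{N-1}\|^2}\,\psi_{N-1}(\mu;\varepsilon,\varepsilon)^2\|P_\mu\|^2 .
\label{eq:coh}
\end{equation}
In the sum only $\lambda_1\to\infty$ and $\lambda_N\to-\infty$ are unbounded. By the reflection formula, the two reciprocal gamma factors containing a large $\lambda_1$ have product $O(\varepsilon\lambda_1^{-1-\theta(N-1)})$, and likewise for $\lambda_N$. Also $f_\theta(d)=O(d^{2\theta})$. Hence the term indexed by $\lambda$ is at most
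\[
C\varepsilon^{2r(\lambda)+2l(\lambda)}(1+|\lambda_1|)^{-2}(1+|\lambda_N|)^{-2},
\]
with $C$ independent of $\lambda$ and of small $\varepsilon$. Divide (\ref{eq:coh}) by $\varepsilon^{2r(\mu)+2l(\mu)}$ and let $\varepsilon\downarrow0$. Since $\|V_N\|\to1$, dominated convergence completes the proof. \qed

\section{Proof of Theorem \ref{thm:main}}

We pass to the limit separately for positions and for momenta.

\begin{lemma}\label{lem:pos}
Almost surely $\xi_N$ converges to a configuration $\xi$ with law $\sigma$. Up to null sets, $\xi$ generates the tail $\sigma$-field of $(u^{(N)})$.
\end{lemma}

\noindent{\it Proof.} Take $X_i\in(-N/2,N/2]$ and put $y_i=N^{-1}\cot(\pi X_i/N)$. Since $t_i=(-1+\ri Ny_i)/2$, the rows $(Ny_i)_{i\le N}$ form an interlacing array with Dixon--Anderson backward transitions. Assiotis and Najnudel \cite{AN21} proved the following for every such array. Almost surely the positive $y_i$ and the negative $y_i$, each listed in order of decreasing modulus, converge termwise to square summable sequences, and $\sum y_i$ and $\sum y_i^2$ converge. These limits label the extreme components of the law of the array, and so they generate its tail $\sigma$-field.

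The termwise convergence gives $\xi_N\to\xi$, the nonzero limits being $1/(\pi X)$, $X\in\xi$. It remains to show that the limits of the two sums are functions of $\xi$. As $\sigma_N$ has intensity one, $\E\sum_{|X_i|>R}y_i^2\le C/R$. By \cite{NV21}, the number of points of $\sigma_N$ in an arc of length $x$ has variance at most $C\log(2+x)$. Summation by parts against the centered variable $\xi_N((R,x])-\xi_N([-x,-R))$ gives
\[
\E\Big|\sum_{|X_i|>R}y_i\Big|\le C\int_R^\infty\frac{\sqrt{\log(2+x)}}{x^2}\,dx .
\]
Both bounds are uniform in $N$ and tend to zero. Hence, for $k=1,2$, $\lim\sum y_i^k$ is the limit in probability of $\sum_{X\in\xi,|X|\le R}(\pi X)^{-k}$ as $R\to\infty$. \qed

\medskip
Fix a type, let $B=\bigcup_N\bS_N^{r,l}$, and write $m_N$ and $O$ for $m_N^{r,l}$ and $O_{r,l}$. For a set $V$ we write $\lambda\in V$ when $\omega_N(\lambda)\in V$.

\begin{lemma}\label{lem:mom}
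There is a $\sigma$-finite measure $M=M_{r,l}$ on $O$ with the following properties.

\noindent{\rm (a)} For $\mu,\mu'\in B$ and $\chi_N,\chi$ as in Theorem \ref{thm:main} (iii),
\[
\sum_{\lambda\in\bS_N^{r,l}}m(\lambda)L(\lambda,\mu)L(\lambda,\mu')\chi_N(\lambda)\longrightarrow\int L(\omega,\mu)L(\omega,\mu')\chi(\omega)\,M(d\omega).
\]
{\rm (b)} The functions $L(\cdot,\mu)$, $\mu\in B$, span a dense subspace of $L^2(M)$.

\noindent{\rm (c)} Every point of $O$ has an open neighborhood $V$ such that $\limsup m_N(V)<\infty$ and $\int g\,\chi_N\,dm_N\to\int g\,\chi\,dM$ for all bounded continuous $g$ supported in $V$.
\end{lemma}

\noindent{\it Proof.} Consider paths $\lambda(1)\prec\lambda(2)\prec\cdots$ which eventually lie in $B$. To the cylinder set that prescribes $\lambda(1),\dots,\lambda(n)$, with $\lambda(n)\in B$, give the mass
\[
m(\lambda(n))\prod_{k=2}^nL(\lambda(k),\lambda(k-1)).
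\]
By the second identity in (\ref{eq:key}) these masses are consistent. They define a $\sigma$-finite measure $\bm$ whose backward transitions are $L$.

For $\mu\in\bS_n^{r,l}$ and $N\ge n$, $L(\lambda(N),\mu)$ is the conditional probability of $\lambda(n)=\mu$ given the path from level $N$ on. Decompose according to the last level, below a finite horizon, at which it exceeds $c>0$. This gives
\[
\bm\Big(\sup_{N\ge n}L(\lambda(N),\mu)>c\Big)\le m(\mu)/c .
\]
Hence the event $A$ that $\limsup_NL(\lambda(N),\mu)>0$ for some $\mu\in B$ is a countable union of tail events of finite measure.

The restriction of $\bm$ to each of these events again has backward transitions $L$. By the reverse martingale theorem, $L(\lambda(N),\cdot)$ converges almost everywhere on $A$ to the conditional law of $\lambda(n)$ given the tail, for every $n$. By Scheff\'e's lemma the convergence is in $\ell^1(\bS_n)$. Since $|P_\mu(u)|\le P_\mu(1^n)$ on the torus, (\ref{eq:L}) converges uniformly. By \cite{OO98}, almost every path in $A$ therefore converges to some $\omega\in O$, and the conditional law is $L(\omega,\cdot)$. Let $M$ be the image of $\bm|_A$. Then $\int L(\cdot,\mu)^2dM\le\int L(\cdot,\mu)\,dM\le m(\mu)$ for $\mu\in B$, so $M$ is $\sigma$-finite.

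The sum in (a) equals $\int\1(\lambda(n)=\mu)L(\lambda(N),\mu')\chi_N(\lambda(N))\,d\bm$. Outside $A$ the integrand tends to zero, and (a) follows by dominated convergence.

If $G\in L^2(M)$ is orthogonal to all $L(\cdot,\mu)$, $\mu\in B$, then $G(\omega)\1_A$ has integral zero over each of the above cylinder sets. Their indicators span a dense subspace of $L^2(\bm)$, so $G=0$. This is (b).

For (c), let $\mu\in B$ and $L(\omega_0,\mu)>c>0$. Since $L(\lambda(N),\mu)\to L(\omega_0,\mu)$ along every sequence tending to $\omega_0$, there is a neighborhood $V$ on which $L(\lambda,\mu)>c$ for all large $N$. Then $m_N(V)\le m(\mu)/c$. Now apply (a) with $\mu'=\mu$ to the multiplier $g\chi_N/L(\cdot,\mu)^2$. \qed

\medskip
Part (c) contains Theorem \ref{thm:main} (i). For $\mu\in\bS_n^{r,l}$ put
\[
F_\mu^N=\E[\Psi_\mu(u^{(n)})\,|\,u^{(N)},u^{(N+1)},\dots],\qquad F_\mu=\E[\Psi_\mu(u^{(n)})\,|\,\xi].
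\]
By Lemma \ref{lem:pos}, $F_\mu^N\to F_\mu$ in $L^2$. The $F_\mu$ span a dense subspace of $L^2(\sigma)$. Indeed, if $G(\xi)$ is orthogonal to all of them, the Markov property gives $\E[G|u^{(1)},\dots,u^{(n)}]=\E[G|u^{(n)}]=0$ for every $n$, and so $G=0$.

Types are monotone along paths, so iteration of (\ref{eq:key}) gives
\[
F_\mu^N=\sum_{\lambda\in\bS_N^{r,l}}L(\lambda,\mu)\Psi_\lambda(u^{(N)}).
\]
Thus $\langle\widehat\chi_NF_\mu^N,F_{\mu'}^N\rangle$ vanishes if $\mu$ and $\mu'$ have different types, and is the sum in Lemma \ref{lem:mom} (a) otherwise. With $\chi_N=1$ this shows that $F_\mu\mapsto L(\cdot,\mu)$ extends to an isometry $U$. By (b) it is onto, and (ii) follows.

Let $F,F'$ be finite linear combinations of the $F_\mu$, and let $F^N,F'^N$ be the same combinations of the $F_\mu^N$. By (a),
\[
\langle\widehat\chi_NF^N,F'^N\rangle\to\langle U^{-1}\chi UF,F'\rangle,\qquad
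\|\widehat\chi_NF^N\|\to\|U^{-1}\chi UF\| .
\]
Choosing $F'$ close to $U^{-1}\chi UF$, we get $\widehat\chi_NF^N\to U^{-1}\chi UF$ in $L^2$. As the operators are uniformly bounded, (iii) follows by approximating $G$ by such an $F$.

For (iv), note that
\[
E_N(\lambda)=\frac{2\pi^2}{N^2}\sum_\pm\Big(\theta N|\lambda^\pm|+\sum_i(\lambda_i^\pm)^2-\theta\sum_j\big((\lambda^\pm)'_j\big)^2\Big).
\]
In each sum of squares the terms with index above $k$ add up to at most $|\lambda^\pm|^2/k$. So $E_N(\lambda(N))\to E(\omega)$ whenever $\lambda(N)\to\omega$, and (iii) applies to $e^{-tE_N}$. It also applies to $e^{2\pi\ri s|\lambda|/N}$, which is the multiplier of the shift $\tau_s$. For bounded continuous $G$ on $\mM$ we have $G(\tau_s\xi_N)\to G(\tau_s\xi)$, and this gives the formula for the shifts.

Put $T_t=U^{-1}e^{-tE}U$. Multiplication by $G(\xi_N)$ preserves convergence in $L^2$. Hence, by repeated use of (iii), the stationary expectation of a product of bounded continuous functions $G_1,\dots,G_k$ at times $t_1<\dots<t_k$ tends to
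\[
\int G_1\,T_{t_2-t_1}\big(G_2\cdots T_{t_k-t_{k-1}}G_k\big)\,d\sigma .
\]
The one-time marginals are tight, so (iv) is proved. \qed

\section{Proof of Theorem \ref{thm:content}}

We keep the notation $m_N$, $M$, $O$ for a fixed type, and $N$ is always large. Inside a neighborhood $V$ from Lemma \ref{lem:mom} (c) we have $M\le\liminf m_N$ on open sets and $M\ge\limsup m_N$ on closed sets. To show that a set is $M$-null, it is enough to do so near each of its points in $O$. The map $\lambda\mapsto(-\lambda_N,\dots,-\lambda_1)$ preserves $m$ and $L$ and exchanges right and left, so we argue on the right only.

For $j\in\Z$ put $\kappa_j=\sharp\{i:\lambda_i\ge j\}$. Then $\kappa_j/N$ is the coordinate $k_j$ defined by $k_j=b_j^+$ for $j\ge1$ and $k_j=1-b^-_{1-j}$ for $j\le0$.

Suppose that $\lambda+e_i$, obtained by adding one to $\lambda_i$, is a signature. The added box has content $x=\ell_i$, and we put $x'=x+1-\theta$. By (\ref{eq:m}),
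\begin{equation}
\frac{m(\lambda+e_i)}{m(\lambda)}=\frac{x^2}{(x'+\theta N)^2}\prod_{k\ne i}g(x-\ell_k),\qquad
g(d)=\frac{(d+\theta)(d+1)}{d\,(d+1-\theta)} .
\label{eq:ratio}
\end{equation}
If $x=0$, the factor $x^2$ is omitted and $r$ increases by one. If $x'+\theta N=0$, that factor is omitted and $l$ decreases by one. Otherwise the type is unchanged. Note that $g(x-\ell)$ is the product of the values of $(s-\ell+\theta)/(s-\ell)$ at $s=x$ and $s=x'$. Over equal rows these factors telescope:
\begin{equation}
\prod_{n_1<k\le n_2}\frac{s-\ell_k+\theta}{s-\ell_k}=\frac{s-j+\theta n_2}{s-j+\theta n_1}
\qquad\mbox{if }\lambda_k=j\mbox{ for }n_1<k\le n_2 .
\label{eq:tel}
\end{equation}

We also need some points of $O$. By the Pieri rules \cite{Mac95}, each factor of (\ref{eq:phi}), multiplied over $u_1,\dots,u_n$, acts on the Jack basis with nonnegative coefficients. The factor of a right particle adds, and that of a left particle removes, every horizontal strip with a positive coefficient. So if $b_1^\pm<1$ we have:
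\begin{description}
\item[(P1)] $L(\omega,\mu)>0$ if $\mu$ has no more positive parts than $\omega$ has right particles, and no more negative parts than $\omega$ has left particles;
\item[(P2)] $L(\omega,(1))>0$ if $\delta^+>0$, and $L(\omega,(1,-1))>0$ if $\delta^+\delta^->0$.
\end{description}

For a partition $\nu$ put $Z_z(\nu)=\prod(z+c)^2/(H(\nu)H'(\nu))$, and let $Z_z^*(\nu)$ be the same expression with the vanishing factors omitted. These are the weights of the $z$-measures \cite{BO05}. Specializing both sets of variables in (\ref{eq:Cauchy}) gives
\begin{equation}
\sum_\nu Z_z(\nu)s^{|\nu|}=(1-s)^{-z^2/\theta}.
\label{eq:Zsum}
\end{equation}

\begin{lemma}\label{lem:soft}
Fix integers $I\ge0$ and $J$ and a constant $K$, and put $z=J-\theta I$. There is $\eta>0$ with the following property. Let $\lambda^0\in\bS_N$ satisfy $|(\lambda^0)^\pm|\le KN$, $\lambda^0_{I+1}=J$, $\kappa_J\ge N/K$, and $\lambda_I^0\ge N/K$ if $I\ge1$. Let $\lambda$ arise by adding $\nu_i$ to $\lambda^0_{I+i}$ for each $i$, where $\nu$ is a partition with $|\nu|\le\eta N$. Then, uniformly,
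\[
m(\lambda)=m(\lambda^0)\,Z_z^*(\nu)\,e^{O(|\nu|/N)} .
\]
Moreover, $\lambda$ and $\lambda^0$ have the same type if and only if $Z_z(\nu)\ne0$, and they always have the same $l$.
\end{lemma}

\noindent{\it Proof.} Add the boxes of $\nu$ one at a time. A box of content $c$ in $\nu$ has content $x=z+c=O(\eta N)$ in $\lambda$, which gives the assertions on types. Apply (\ref{eq:hooks}) to $\nu$ with $n=\kappa_J-I$ rows. The ratio (\ref{eq:ratio}) divided by the corresponding ratio for $Z_z^*$ is
\[
\frac{(c+\theta n)(c+1-\theta+\theta n)}{(x'+\theta N)^2}\prod_{k\le I}g(x-\ell_k)\prod_{k>\kappa_J}g(x-\ell_k).
\]
Put $\tilde\ell_k=J-\theta(k-1)$. By (\ref{eq:tel}) this equals
\[
\frac{(x-J+\theta N)(x'-J+\theta N)}{(x'+\theta N)^2}\prod_{k\le I}g(x-\ell_k)\prod_{k>\kappa_J}\frac{g(x-\ell_k)}{g(x-\tilde\ell_k)} .
\]
For small $\eta$, all arguments of $g$ have modulus at least a constant times $N$. We have $g(d)=1+O(1/d)$, $(\log g)'(d)=O(d^{-2})$ and $\sum_{k>\kappa_J}|\ell_k-\tilde\ell_k|=O(N)$. So the expression is $1+O(1/N)$. \qed

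\medskip
Using the lemma on both sides with $I=J=0$, we get
\begin{equation}
m(\lambda)=Z_0^*(\lambda^+)Z_0^*(\lambda^-)\,e^{O((|\lambda^+|+|\lambda^-|)/N)}\qquad\mbox{if }|\lambda^\pm|\le\eta N .
\label{eq:small}
\end{equation}

Let $S_{I,J}$ be the set of $\omega$ with $\gamma^+=0$, exactly $I$ right particles, and $k_J>0=k_{J+1}$. These sets cover all $\omega$ with $\gamma^+=0$ and finitely many nonzero $a_i^+,b_j^+$. Let $r_{I,J}$ be the number of boxes $(i,j)$, $i\ge1$, of content zero with $i\le I$ or $j\le J$. The next lemma says that a finite excitation must be neutral.

\begin{lemma}\label{lem:neutral}
$M_{r,l}(S_{I,J})=0$ unless $J=\theta I$ and $r_{I,J}=r$.
\end{lemma}

\noindent{\it Proof.} Let $\omega_0\in S_{I,J}\cap O$. For $\lambda$ near $\omega_0$ put $\nu_i=(\lambda_{I+i}-J)_+$, and let $\lambda^0$ be $\lambda$ with $\nu$ removed. Then $\lambda^0$ satisfies the assumptions of Lemma \ref{lem:soft} with a fixed $K$, and $r(\lambda^0)=r_{I,J}$. Also $|\nu|/N=s(\omega_N(\lambda))+O(1/N)$, where the continuous function
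\[
s=\delta^+-\sum_{i\le I}a_i^+-\sum_{0<j\le J}k_j+\sum_{J<j\le0}k_j
\]
vanishes on $S_{I,J}$.

If $r_{I,J}>r$, no signature of type $(r,l)$ is near $\omega_0$, and $M$ vanishes there. The case $r_{I,J}<r$ cannot occur. Indeed, if $\lambda(N)\to\omega_0$ then $\lambda^0(N)\to\omega_0$. By monotonicity of types we would have $L(\omega_0,\mu)=0$ for all $\mu$ of type $(r,l)$, contrary to $\omega_0\in O$.

Let $r_{I,J}=r$ and $z=J-\theta I\ne0$. Take $V$ from Lemma \ref{lem:mom} (c). Choose $\eta>0$ and a smaller neighborhood $V'$ such that $\lambda\in V'$ stays in $V$ when $\nu$ is replaced by any partition of size at most $\eta N$. By (\ref{eq:Zsum}), $\sum_{|\nu|\le n}Z_z(\nu)\sim\mathrm{const}\cdot n^{z^2/\theta}$. Applying Lemma \ref{lem:soft} for each fixed $\lambda^0$ and summing over $\lambda^0$, we obtain
\[
\limsup_Nm_N(V'\cap\{s<\varepsilon\})\le C(\varepsilon/\eta)^{z^2/\theta}\limsup_Nm_N(V).
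\]
Letting $\varepsilon\downarrow0$ gives $M(V'\cap S_{I,J})=0$. \qed

\medskip
\noindent{\it Proof of (i).} Let $\theta=p/q$. The boxes of content zero are $(qk+1,pk+1)$, $k\ge0$. A signature of type $(r,l)$ has $\lambda_{qr+1}\le pr$, so $M$ is carried by the union of the $S_{I,J}$. By Lemma \ref{lem:neutral} it is carried by $S_{qr,pr}$. Together with the same statement on the left, this shows that $M$ is carried by the set $\mathcal C$ of all $\omega$ with $\gamma^\pm=0$, with $qr$ right and $ql$ left particles, and with
\[
1=k_{-pl}>k_{1-pl}\ge\dots\ge k_{pr}>k_{pr+1}=0 .
\]
This is the set described in the theorem. By (P1), applied to
\[
\lambda^*=\big((pr)^{qr},0,\dots,0,(-pl)^{ql}\big),
\]
we have $\mathcal C\subset O$.

Call $\lambda$ {\it regular} if its first $qr$ parts are at least $pr$, its last $ql$ parts are at most $-pl$, and the others lie in $[-pl,pr]$. Near a point of $\mathcal C$ the signatures of type $(r,l)$ are exactly the regular ones. As coordinates of a regular signature take the numbers $\ell=\ell_i$ of its first $qr$ and last $ql$ rows, and the numbers $h=j-1-\theta\kappa_j$ for $-pl<j\le pr$. By (\ref{eq:tel}) and $\theta q=p$,
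\begin{equation}
\prod_{k=1}^N\frac{s-\ell_k+\theta}{s-\ell_k}=\frac{s+\theta N}{s}\prod_\ell\frac{s-\ell+\theta}{s-\ell}\prod_h\frac{s-h-1}{s-h} .
\label{eq:G}
\end{equation}
Adding a box of content $x$ either moves one $\ell=x$ to $x+1$, or moves one $h=x$ to $x-\theta$. In the latter case, after the moving row is deleted from (\ref{eq:G}), the factor of this $h$ becomes $(s-x-1)/(s-x+\theta)$, whose values at $x$ and $x'$ have product one. So in both cases (\ref{eq:ratio}) equals
\begin{equation}
\frac{x(x+\theta N)}{x'(x'+\theta N)}\prod_{\ell}g(x-\ell)\prod_{h}\frac{(x-h-1)(x-h-\theta)}{(x-h)(x-h+1-\theta)},
\label{eq:ratio2}
\end{equation}
where the moving coordinate is left out of the products.

Put $w_\theta(d)=\Gamma(d)/\Gamma(d+1-\theta)$ and
\[
W(\ell)=\begin{cases}w_\theta(\ell)\,w_\theta(\ell+\theta N),&\ell>0,\\ w_\theta(\theta-\ell)\,w_\theta(\theta-\ell-\theta N),&\ell<0,\end{cases}
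\qquad
\widetilde W(h)=w_{1/\theta}\Big(-\frac h\theta\Big)w_{1/\theta}\Big(N+\frac{h+1}\theta\Big).
\]
For all regular $\lambda$ we then have
\begin{equation}
m(\lambda)=c_N\,\frac{\prod_{\ell>\ell'}f_\theta(\ell-\ell')\prod_{h>h'}f_{1/\theta}((h-h')/\theta)}{\prod_{\ell,h}(\ell-h-1)(\ell-h-\theta)}\prod_\ell W(\ell)\prod_h\widetilde W(h).
\label{eq:closed}
\end{equation}
Indeed, each move multiplies the right side by (\ref{eq:ratio2}), and the moves and their inverses connect all regular signatures.

To find the size of $c_N$, take $\lambda=\lambda^*$. By (\ref{eq:small}), $m(\lambda^*)$ has a finite positive limit. The coordinates of $\lambda^*$ form two fixed clusters, near $0$ and near $-\theta N$. Since $f_\theta(d)\sim d^{2\theta}$ and $w_\theta(d)\sim d^{\theta-1}$, the product following $c_N$ in (\ref{eq:closed}) is asymptotic to a positive constant times $N$ to the power
\[
\big(2\theta q^2+2p^2/\theta-4pq\big)rl+\big((\theta-1)q+(1/\theta-1)p\big)(r+l)=0 .
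\]
Hence $c_N$ has a finite positive limit. The same asymptotics show that $N^{(p+q)(r+l)}m(\lambda)$ converges to a positive multiple of the density in (\ref{eq:density}). The convergence is uniform while the $x_i$ and $y_j$ stay bounded and away from $\pm1$, coinciding coordinates being allowed. The $(p+q)(r+l)$ coordinates run over a lattice of mesh proportional to $1/N$, so Lemma \ref{lem:mom} (c) identifies $M$ on $\mathcal C$. The formulas for $\Pi$ and $E$ follow by substitution. In particular the $M_{r,l}$ are nonzero and are carried by disjoint sets. \qed

\medskip
For (ii) we need an estimate on a single row, valid for all $\theta$.

\begin{lemma}\label{lem:row}
Fix $i\ge1$ and $K$. There is $C$ such that the following holds. Let $|\lambda^\pm|\le KN$ and $x=\ell_i\ge1$, and let $\ell_{i-1}-\ell_i\ge N/K$ if $i>1$. Put $n_j=(\kappa_j-i)_+$ and $X=x+\theta i$. Then
\[
\frac{m(\lambda+e_i)}{m(\lambda)}\ge\Big(1-\frac Cx\Big)\Big(1+\frac{D}{2X}\Big),\qquad
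D=\sum_{j\ge1}\min\Big(1,\frac{\theta n_j}{X}\Big).
\]
\end{lemma}

\noindent{\it Proof.} The rows $k<i$ contribute $1+O(1/N)$ to (\ref{eq:ratio}). Let $J_0=\lceil3K\rceil$. Rows with $\lambda_k<-J_0$ have $k>N/2$. As in Lemma \ref{lem:soft}, raising them to $-J_0$ changes the product by a factor $1+O(1/N)$. After this change, (\ref{eq:tel}) gives
\[
\prod_{k>i}\frac{s-\ell_k+\theta}{s-\ell_k}=\frac{s+J_0+\theta N}{s+J_0+\theta i}
\prod_{j>-J_0,\ n_j>0}\Big(1+\frac{\theta n_j}{(s-j+\theta i)(s-j+1+\theta i+\theta n_j)}\Big).
\]
Since $n_j>0$ implies $j\le\lambda_i$, every factor of the last product is at least one at $s=x$ and at $s=x'$. For $s=x$ and $j\ge1$ it is at least $1+\min(1,\theta n_j/X)/(2X)$. The remaining factors of (\ref{eq:ratio}) multiply to
\[
\frac{x^2\,(1+O(1/N))}{(x+J_0+\theta i)(x'+J_0+\theta i)}\ge1-\frac Cx ,
\]
where we used $x\le KN$. \qed

\medskip
\noindent{\it Proof of (ii).} If $r=0$ then $\lambda_1\le0$, so $\delta^+=0$. Let $r=1$. As $\theta$ is irrational, $J=\theta I$ forces $I=J=0$, and $r_{0,0}=0$. So all the $S_{I,J}$ are null by Lemma \ref{lem:neutral}.

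Let $\omega_0\in O$ have exactly $i-1$ right particles and lie in no $S_{I,J}$. Then $\gamma^+>0$ or infinitely many $b_j^+$ are positive, so that
\[
D_\eta=\frac{\gamma^+}{\eta}+\sum_j\min\Big(1,\frac{b_j^+}{\eta}\Big)\longrightarrow\infty\qquad(\eta\downarrow0).
\]
Fix a neighborhood $V$ of $\omega_0$ on which Lemma \ref{lem:mom} (c) applies and the conditions of Lemma \ref{lem:row} involving $K$ hold. Let $C'$ be large in terms of $C$, $\theta$ and $i$. Choose $\eta$ so small that $D_\eta>C'$, and that from a smaller neighborhood $V'$ one can raise $\lambda_i$ to $\theta\eta N$ without leaving $V$. The quantity
\[
\sum_{j\ge1}\min\Big(1,\frac{n_j}{\eta N}\Big)=\frac1{\eta N}\Big(|\lambda^+|-\sum_{k\le i}\lambda_k^+-\sum_{j\ge1}(n_j-\eta N)_+\Big)
\]
tends to $D_\eta$ as $\lambda\to\omega_0$. After shrinking $V'$ it exceeds $C'$ on $V'$. It depends only on the rows after the $i$-th, and it is at most $\lambda_{i+1}^+$.

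Fix all rows of some $\lambda\in V'$ except the $i$-th. In the whole range $\lambda_{i+1}\le\lambda_i\le\theta\eta N-\theta$ we then have $D>C'$ and $x>C'-\theta i$. By Lemma \ref{lem:row}, $m(\lambda)$ is nondecreasing in $\lambda_i$ in this range. Therefore
\[
\limsup_Nm_N(V'\cap\{a_i^+<\varepsilon\})\le\frac{\varepsilon}{\theta\eta-\varepsilon}\limsup_Nm_N(V),
\]
and $M(V'\cap\{a_i^+=0\})=0$. Hence $a_i^+>0$ for all $i$, almost everywhere. In particular the four measures are mutually singular.

It remains to see that they are nonzero. Dividing the coefficients of (\ref{eq:Zsum}) by $z^2$ and letting $z\to0$ gives $\sum_{|\nu|=n}Z_0^*(\nu)=1/(\theta n)$. By (\ref{eq:small}), for small $\eta$ the mass $m_N^{1,0}(\eta/2\le\delta^+\le\eta)$ is bounded below. The limit points of these signatures form a compact set, which is contained in $O_{1,0}$ by (P2). So
\begin{equation}
M_{1,0}(\eta/2\le\delta^+\le\eta)>0\qquad\mbox{for all small }\eta>0 .
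\label{eq:low}
\end{equation}
The same argument applies to $M_{0,1}$, and to $M_{1,1}$ with both $\delta^\pm$ in $[\eta/2,\eta]$. \qed

\section{Proof of Corollary \ref{cor:ac}}

By Theorem \ref{thm:main}, we have to show that the image of $M=M_{r,l}$ under $E$ is absolutely continuous for $(r,l)\ne(0,0)$. By symmetry we may assume $r\ge1$. Then $a_1^+>0$ almost everywhere, by Theorem \ref{thm:content}.

Let $\omega_0\in O$ have $a_1^+>0$. Near $\omega_0$, Lemma \ref{lem:row} with $i=1$ gives $m(\lambda+e_1)\ge(1-C/N)m(\lambda)$. Take $V$ from Lemma \ref{lem:mom} (c). For a smaller neighborhood $V'$ and a small $\eta$, every $\lambda\in V'$ satisfies
\[
m(\lambda)\le\frac CN\sum_{0\le k\le\eta N}m(\lambda+ke_1),
\]
where all the signatures on the right lie in $V$ and have the type of $\lambda$. Also $E_N(\lambda+e_1)-E_N(\lambda)\ge c/N$ with $c>0$. Fix $\lambda_2,\dots,\lambda_N$. For an open interval $\Delta$, at most $C(N|\Delta|+1)$ values of $\lambda_1$ give $E_N(\lambda)\in\Delta$. Summing over the other rows,
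\[
m_N(V'\cap\{E_N\in\Delta\})\le C(|\Delta|+1/N)\,m_N(V).
\]
By Lemma \ref{lem:mom} (c), applied to bounded continuous functions of $E_N$, we get $M(V'\cap\{E\in\Delta\})\le C|\Delta|$. This proves absolute continuity.

For rational $\theta$, the density (\ref{eq:density}) with $(r,l)=(1,0)$ shows that the spectrum is $[0,\infty)$. For irrational $\theta$, (\ref{eq:low}) gives points $\omega_0$ in the support of $M_{1,0}$ with $0<a_1^+\le\delta^+<1$ and $E(\omega_0)$ arbitrarily small. Let $\omega_s$ arise from $\omega_0$ by adding $s>0$ to both $a_1^+$ and $\delta^+$. Then $\omega_s\in O_{1,0}$ by (P2). Near $\omega_0$, Lemma \ref{lem:row} gives $m(\lambda+\lfloor sN\rfloor e_1)\ge c_s\,m(\lambda)$ with $c_s>0$, so $\omega_s$ is also in the support. The values $E(\omega_s)$ fill $(E(\omega_0),\infty)$. \qed

\section{Proof of Proposition \ref{prop:form}}

For large $N$, $F$ is a smooth symmetric function of the $N$ particles on the circle. Let $-\mathsf H_N$ be the generator of (\ref{eq:ring}). The function $\mathsf H_NF$ is again smooth and symmetric, and Bochner's identity gives
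\[
4\|\mathsf H_NF\|^2=\E\Big[\sum_{i,j}(\partial_i\partial_jF)^2+\beta\sum_{i<j}\frac{\pi^2(\partial_iF-\partial_jF)^2}{N^2\sin^2(\pi(X_i-X_j)/N)}\Big].
\]
In each configuration, $\partial_iF$ is the value at $X_i$ of a function with fixed compact support and uniformly bounded $C^1$ norm. So a term of the second sum vanishes unless one of its two points is in this support, and it is at most $C/(1+\mathrm{dist}(X_i,X_j)^2)$. The numbers of points in arcs of unit length are bounded in $L^2$ by \cite{NV21}. Hence $\sup_N\|\mathsf H_NF\|<\infty$.

By Theorem \ref{thm:main} (iii), the spectral measure of $F$ for $\mathsf H_N$ converges weakly to that for $\mathsf H$. The second moments are bounded, so $F$ is in the domain of $\mathsf H$ and the first moments converge. Therefore
\[
\langle F,\mathsf HF\rangle=\lim_{N\to\infty}\frac12\E\sum_i(\partial_iF)^2(\xi_N)=\frac12\E\sum_{X\in\xi}\Big(\frac{\partial F}{\partial X}\Big)^2 ,
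\]
where the last step uses the same $L^2$ bound. \qed

\begin{thebibliography}{99}
\footnotesize
\bibitem{AL26} T. Assiotis and F. Li, Infinite-dimensional Dyson Brownian motion(s), arXiv:2609.26386.
\bibitem{AN21} T. Assiotis and J. Najnudel, The boundary of the orbital beta process, Mosc. Math. J. {\bf 21} (2021), 659--694.
\bibitem{AN26} T. Assiotis and J. Najnudel, Moments of C$\beta$E field partition function, $\mathsf{Sine}_\beta$ correlations and stochastic zeta, arXiv:2602.08739.
\bibitem{BO01} A. Borodin and G. Olshanski, Infinite random matrices and ergodic measures, Comm. Math. Phys. {\bf 223} (2001), 87--123.
\bibitem{BO05} A. Borodin and G. Olshanski, Z-measures on partitions and their scaling limits, European J. Combin. {\bf 26} (2005), 795--834.
\bibitem{CL01} E. C\'epa and D. L\'epingle, Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited, ESAIM Probab. Stat. {\bf 5} (2001), 203--224.
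\bibitem{Dys62} F. J. Dyson, A Brownian-motion model for the eigenvalues of a random matrix, J. Math. Phys. {\bf 3} (1962), 1191--1198.
\bibitem{Ha94} Z. N. C. Ha, Exact dynamical correlation functions of Calogero--Sutherland model and one-dimensional fractional statistics, Phys. Rev. Lett. {\bf 73} (1994), 1574--1577.
\bibitem{Hal91} F. D. M. Haldane, ``Fractional statistics'' in arbitrary dimensions: a generalization of the Pauli principle, Phys. Rev. Lett. {\bf 67} (1991), 937--940.
\bibitem{Kad97} K. W. J. Kadell, The Selberg--Jack symmetric functions, Adv. Math. {\bf 130} (1997), 33--102.
\bibitem{KT10} M. Katori and H. Tanemura, Non-equilibrium dynamics of Dyson's model with an infinite number of particles, Comm. Math. Phys. {\bf 293} (2010), 469--497.
\bibitem{KT13} M. Katori and H. Tanemura, Complex Brownian motion representation of the Dyson model, Electron. Commun. Probab. {\bf 18} (2013), no. 4.
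\bibitem{KOV04} S. Kerov, G. Olshanski and A. Vershik, Harmonic analysis on the infinite symmetric group, Invent. Math. {\bf 158} (2004), 551--642.
\bibitem{KS09} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, Duke Math. J. {\bf 146} (2009), 361--399.
\bibitem{LPS95} F. Lesage, V. Pasquier and D. Serban, Dynamical correlation functions in the Calogero--Sutherland model, Nuclear Phys. B {\bf 435} (1995), 585--603.
\bibitem{Mac95} I. G. Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed., Oxford University Press, 1995.
\bibitem{NV21} J. Najnudel and B. Vir\'ag, Uniform point variance bounds in classical beta ensembles, Random Matrices Theory Appl. {\bf 10} (2021), 2150033.
\bibitem{Nak14} F. Nakano, Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble, J. Stat. Phys. {\bf 156} (2014), 66--93.
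\bibitem{Ner03} Yu. A. Neretin, Rayleigh triangles and non-matrix interpolation of matrix beta integrals, Sb. Math. {\bf 194} (2003), 515--540.
\bibitem{Oko97} A. Okounkov, On $n$-point correlations in the log-gas at rational temperature, preprint, 1997.
\bibitem{OO97} A. Okounkov and G. Olshanski, Shifted Jack polynomials, binomial formula, and applications, Math. Res. Lett. {\bf 4} (1997), 69--78.
\bibitem{OO98} A. Okounkov and G. Olshanski, Asymptotics of Jack polynomials as the number of variables goes to infinity, Int. Math. Res. Not. (1998), no. 13, 641--682.
\bibitem{Ols03a} G. Olshanski, The problem of harmonic analysis on the infinite-dimensional unitary group, J. Funct. Anal. {\bf 205} (2003), 464--524.
\bibitem{Ols03b} G. Olshanski, Probability measures on dual objects to compact symmetric spaces and hypergeometric identities, Funct. Anal. Appl. {\bf 37} (2003), 281--301.
\bibitem{Osa12} H. Osada, Infinite-dimensional stochastic differential equations related to random matrices, Probab. Theory Related Fields {\bf 153} (2012), 471--509.
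\bibitem{Osi12} A. Osinenko, Harmonic analysis on the infinite-dimensional unitary group, J. Math. Sci. {\bf 181} (2012), 886--913.
\bibitem{QV25} Y. Qu and B. Valk\'o, On the pair correlation function of the $\mathrm{Sine}_\beta$ process, arXiv:2509.15446.
\bibitem{Spo87} H. Spohn, Interacting Brownian particles: a study of Dyson's model, in: Hydrodynamic Behavior and Interacting Particle Systems, IMA Vol. Math. Appl. {\bf 9}, Springer, 1987, 151--179.
\bibitem{Sut72} B. Sutherland, Exact results for a quantum many-body problem in one dimension. II, Phys. Rev. A {\bf 5} (1972), 1372--1376.
\bibitem{Suz25} K. Suzuki, The infinite Dyson Brownian motion with $\beta=2$ does not have a spectral gap, Bull. Lond. Math. Soc. {\bf 57} (2025).
\bibitem{Tsa16} L.-C. Tsai, Infinite dimensional stochastic differential equations for Dyson's model, Probab. Theory Related Fields {\bf 166} (2016), 801--850.
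\bibitem{VV09} B. Valk\'o and B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, Invent. Math. {\bf 177} (2009), 463--508.
\end{thebibliography}

\end{document}
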